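\documentclass[11pt,reqno,oneside]{amsart}
\usepackage{amsmath,amssymb,geometry,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Sph}{\mathbb S}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\ba}{\mathbf a}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{How Singularities Disappear in Inverse Mean Curvature Flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Under the inverse mean curvature flow, a vertex of a convex body in $\R^{n+2}$ stays fixed until its tangent cone becomes flat. We determine how the vertex then disappears. For every vertex we find the exact H\"older exponent of the hypersurface at the waiting time and the exponent of the rate at which it detaches. If the body meets its tangent cone to high enough order, the rescaled flow converges, on both sides of the waiting time, to a rotationally symmetric self-similar profile depending only on the dimension. The optimal regularity is then $C^{1,\alpha}$ with $\alpha=n/(n+1+2\sqrt{2n})$. No symmetry is assumed. The exponent is selected by a Fisher--KPP front, and the rates carry its logarithmic correction. We compute the exponents for all convex polyhedra in $\R^3$. The cube follows the universal law and the regular dodecahedron does not.
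\end{abstract}
\maketitle

\section{Introduction}
A family of hypersurfaces $\Sigma_t^{n+1}\subset\R^{n+2}$, $n\ge1$, moves by the \emph{inverse mean curvature flow} (IMCF) when it has a parametrization $X$ with
\[\partial_tX=H^{-1}\nu,\]
where $\nu$ is the outer unit normal and $H>0$ is the mean curvature. Gerhardt \cite{Ge1} and Urbas \cite{Ur} showed that closed star-shaped solutions exist for all time and become round. Huisken and Ilmanen built a weak theory to prove the Riemannian Penrose inequality \cite{HI1}, and they studied its regularity in \cite{HI2}. Non-compact solutions were treated in \cite{DH,CD}.

This flow does not round off corners at once. Starting from the question of what becomes of a cube, Choi and Hung \cite{CH} proved that the tangent cone at a singular point of a convex hypersurface itself moves by IMCF. The point stays fixed until an explicit time $T$, at which the cone is flat. Their theorem says when a singularity is removed, and in this paper we ask how. How regular is $\Sigma_T$ at the point? How fast does the hypersurface leave it? Is there a model for the transition? The tangent cone, which is a hyperplane at time $T$, answers none of these questions.

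A formal computation shows what to expect. A nearly flat graph over $\R^{n+1}$ moves approximately by
\begin{equation}\label{model}
-f_t\,\Delta f=1 .
\end{equation}
This equation has the conical solution $\theta|x|$, where $\theta=\sqrt{2(T-t)/n}$. It has two independent scalings, so dimensional analysis does not determine the length scale of the transition. Put $\theta=e^{-n\tau}$, $\rho=\ln|x|$ and $f=\theta|x|(1+W)$. To first order in $W$,
\[W_\tau=W_{\rho\rho}+(n+1)W_\rho+\Delta_{\Sph^n}W+2nW .\]
Thus the cone is an unstable state, and a perturbation $W\sim|x|^\mu$ invades it with speed
\begin{equation}\label{speed}
c_\mu=n+1+\mu+\frac{2n}{\mu}.
\end{equation}
As for the Fisher--KPP equation, one expects steep perturbations to travel with the least of these speeds. We therefore fix the constants
\begin{equation}\label{constants}
k=\sqrt{2n},\qquad c=c_k=n+1+2k,\qquad \alpha=\frac nc=\frac{n}{n+1+2\sqrt{2n}}.
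\end{equation}

We now describe the results. A \emph{vertex} of a convex body is a point whose tangent cone contains no line. In $\R^3$ these are all the points with a positive waiting time. Each vertex has an order of contact $\kappa\in[0,\infty]$: before time $T$, the hypersurface deviates from its tangent cone like $|x|^{1+\kappa}$ (Definition \ref{def-kappa}). Theorem \ref{thm-exp} shows that at every vertex the pointwise H\"older exponent of $\Sigma_T$ is exactly $1+\alpha_\kappa$, and the exponent of detachment is $(1+\alpha_\kappa)/(2\alpha_\kappa)$, where
\begin{equation}\label{alphak}
\alpha_\kappa=n/c_{\min\{\kappa,k\}},\qquad \alpha_0=0.
\end{equation}
In particular $\Sigma_T$ is never better than $C^{1,\alpha}$ at a vertex.

Our main result, Theorem \ref{thm-main}, shows that the removal is universal when $\kappa>k$. After rescaling, the flow converges before, at and after time $T$ to one radial self-similar solution of \eqref{model}. The initial body enters only through a constant factor in the length scale. As a consequence (Corollary \ref{cor-rates}), the height of $\Sigma_T$ over its tangent plane at the vertex $0$, and the distance from $0$ to the later hypersurfaces, satisfy
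\[f(x,T)\sim A_1|x|^{1+\alpha}\big|\ln|x|\big|^{-\frac{3\alpha}{2k}},\qquad
\dist(0,\Sigma_{T+s})\sim A_2\,s^{\frac{1+\alpha}{2\alpha}}|\ln s|^{\frac3{2k}} .\]

A polyhedron coincides with its tangent cone near a vertex, but its order of contact is finite at all positive times, because the flat faces transmit information instantly. Theorem \ref{thm-poly} computes $\kappa$ at every vertex of every convex polyhedron in $\R^3$. It depends only on the largest face angle. The cube turns out to have $\kappa>k$, so at time $\ln\frac43$ its corners are of class $C^{1,(\sqrt2-1)/2}$ and no better (Example \ref{ex-cube}).

The function $\Delta f$ in \eqref{model} solves a very fast diffusion equation. For such equations, anomalous self-similar exponents were studied by King \cite{Ki}, delayed regularization is discussed in \cite{Va}, and tail-dependent convergence rates near extinction are proved in \cite{FVWY,FKW}. The focusing solution of Aronson and Graveleau \cite{AG} is an analogue of our profile for the porous medium equation. We know of no earlier description of the IMCF at a waiting time. The logarithmic delay of KPP fronts is due to Bramson \cite{Br}, and our treatment of the leading edge through the heat equation on a half-line follows the ideas of \cite{HNRR,NRR}. Those results do not apply here: the equation is fully nonlinear, and behind the front the solution is unbounded and the diffusion degenerates. We handle this with a one-sided linearization which needs no smallness of second derivatives (Lemma \ref{lem-contact}), and with the monotonicity of the flow in time, which replaces a boundary condition behind the front.

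\section{Preliminaries and Definitions}
Throughout, $\hat\Sigma_0\subset\R^{n+2}$ is a compact convex set with non-empty interior, and its boundary $\Sigma_0$ contains the origin. Its tangent cone at the origin is the cone $\cC\hat\Gamma_0$ over a set $\hat\Gamma_0\subset\Sph^{n+1}$ with boundary $\Gamma_0$. We always assume that the origin is a vertex.

\begin{definition}[\cite{CH}]
Exhaust $\hat\Sigma_0$ from inside by smooth strictly convex bodies $\hat\Sigma_{0,\epsilon}$, and let $\hat\Sigma_{t,\epsilon}$ be their evolutions by IMCF. The weak solution $\Sigma_t$ is the boundary of $\hat\Sigma_t=\overline{\bigcup_\epsilon\hat\Sigma_{t,\epsilon}}$. The weak solution $\Gamma_t=\partial\hat\Gamma_t$ in $\Sph^{n+1}$ is defined in the same way.
\end{definition}

\begin{theorem}[{\cite[Sections 2 and 3]{CH}}]\label{thm-CH}
The sets $\hat\Sigma_t$ are convex and $|\Sigma_t|=e^t|\Sigma_0|$. Let $T=\ln|\Sph^n|-\ln|\Gamma_0|>0$. Then $0\in\Sigma_t$ exactly for $t\le T$, and for $t<T$ the tangent cone of $\Sigma_t$ at $0$ is $\cC\Gamma_t$. There is $t_*<T$ such that $\Gamma_t$ is a smooth solution on $(t_*,T)$. If $n=1$, or if $\Gamma_0$ is smooth and strictly convex, then $t_*=0$.
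\end{theorem}

Suppose that $e_{n+2}$ is interior to $\cC\hat\Gamma_{t_0}$. For $x\in\R^{n+1}$ and $t\ge t_0$ we put
\[f(x,t)=\inf\{z:(x,z)\in\hat\Sigma_t\}\in(-\infty,\infty].\]
For $t_0\le t<T$ we write $\cC\Gamma_t$ as the graph of $g(\cdot,t)$, and we put $w=f-g\ge0$. The function $f$ is convex in $x$ and non-increasing in $t$. Since $\hat\Sigma_t$ increases with continuous area, $f$ is lower semicontinuous. On some $\bar B_{r_0}\times[t_0,T+1]$ it is continuous and uniformly Lipschitz in $x$. For $t<T$, the quotient $w/|x|$ decreases to $0$ as $x\to0$ along rays. We fix $R$ such that $f=\infty$ for $|x|\ge R$ and $t\le T$.

For graphs, the IMCF reads $-f_t\,Q[f]=1$, where
\[Q[f]=\ba(Df):D^2f,\qquad \ba(p)=\big((1+|p|^2)(I+p\otimes p)\big)^{-1}.\]
We say that a $C^2$ function $\phi$ \emph{touches $f$ from above (below)} at $(x,t)$ if $f-\phi$ has a finite local maximum (minimum) there relative to times $\le t$. As a limit of smooth convex solutions, $f$ is a viscosity solution in the following sense:
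\begin{equation}\label{visc}
\begin{aligned}
&\text{if $\phi$ touches from above,}&&\phi_t<0,\quad D^2\phi\ge0,\quad -\phi_t\,Q[\phi]\ge1;\\
&\text{if $\phi$ touches from below,}&&(-\phi_t)_+\,(Q[\phi])_+\le1.
\end{aligned}
\end{equation}
The round cones
\begin{equation}\label{round}
m(t)|x|-\text{const},\qquad (m^2)'=-\tfrac2n(1+m^2),
\end{equation}
are solutions away from the tip. A smooth hypersurface inside such a cone cannot reach the tip. Hence if $f$ lies above one of these cones at some time, it stays above it as long as $m>0$.

\begin{definition}\label{def-kappa}
Let $t\in(t_*,T)$. The \emph{order of contact} $\kappa\in[0,\infty]$ of the vertex is the supremum of all $b$ such that $\dist(X,\hat\Sigma_t)=O(|X|^{1+b})$ as $X\to0$ in $\cC\Gamma_t$. Equivalently, it is the supremum of all $b$ with $w(x,t)=O(|x|^{1+b})$.
\end{definition}

Lemma \ref{lem-kappa} shows that $\kappa$ does not depend on $t$. We will use two known estimates.

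\begin{theorem}[\cite{CD}]\label{thm-CD}
If a smooth compact convex solution stays for $0\le t\le t_1$ in a round cone with vertex $0$ which is smaller than a half-space, then $H^{-1}\le C(1+t^{-1/2})|X|$ on this interval, where $C$ depends only on the cone.
\end{theorem}

\begin{theorem}[\cite{Sa,Wa}]\label{thm-small}
Let $\lambda\in[0,1]$, and let $\phi$ be a smooth solution of $-\phi_t\,\ba(\lambda D\phi):D^2\phi=1$ with $\phi_t<0$ on a closed parabolic cylinder $K$. Let $K'$ be a smaller concentric cylinder with the same final time. If $u$ is a viscosity solution and $\sup_K|u-\phi|\le\epsilon$, then $u$ is smooth on $K'$, the difference $u-\phi$ solves a linear uniformly parabolic equation there, and
\[\|u-\phi\|_{C^j(K')}\le C_j\sup_K|u-\phi|\quad\text{for all }j.\]
The constant $\epsilon>0$, the $C_j$ and the bounds for the linear equation depend only on $K$, $K'$ and bounds for the derivatives of $\phi$.
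\end{theorem}

This is \cite[Corollary 1.2]{Wa}, which requires ellipticity only near the jet of $\phi$, followed by the Schauder estimates. We apply it only to uniform limits of smooth solutions.

Next we record how the tangent cone becomes flat. For $t<T$ and $x\ne0$ define
\[\theta=\sqrt{2(T-t)/n}=e^{-n\tau},\qquad \rho=\ln|x|,\qquad \omega=x/|x|\in\Sph^n.\]

\begin{lemma}\label{lem-cone}
After a rotation of $\R^{n+2}$, we have $g=\theta|x|(1+h(\omega,\tau))$ for large $\tau$, where $\|h\|_{C^j(\Sph^n)}\le C_je^{-\delta\tau}$ for some $\delta\in(0,1)$ and all $j$.
\end{lemma}
\begin{proof}
For $t\in(t_*,T)$ the link $\Gamma_t$ is smooth, convex and not an equator. So it lies in an open hemisphere and has a strictly convex point. By the strong maximum principle in \cite[Appendix]{CD} it is strictly convex. For $n\ge2$, Gerhardt \cite[Theorem 1.1]{Ge2} proved that $\Gamma_t$ converges to an equator and that its height over this equator, divided by $\theta$, tends to $1$ in $C^\infty$. For $n=1$ the polar curve of $\Gamma_t$ moves by curve shortening flow, so it shrinks to a round point \cite{Ga,Gr,BLZ}, and $g$ is the support function of its central projection. In both cases $h\to0$ in $C^\infty$ after a rotation.

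The equation for $g$ gives $h_\tau=(\Delta_{\Sph^n}+2n)h+O(\|h\|_{C^2}^2+\theta^2)$. The eigenvalues of $\Delta_{\Sph^n}+2n$ are $2n$, $n$ and numbers $\le-2$. Let $N(\tau)=\sup_{\tau'\ge\tau}\|h(\tau')\|_{L^2}$. Integrate the stable modes forward and the unstable modes backward from infinity, and use $\|h\|_{C^2}\le C\|h\|_{L^2}^{3/4}$. This gives
\[N(\tau+1)\le e^{-2}N(\tau)+CN(\tau)^{3/2}+Ce^{-2n\tau}.\]
Hence $N$ decays exponentially, and the lemma follows by interpolation.
\end{proof}

We end this section by constructing the self-similar solution. For a function $U(\xi)$ put
\[\cD U=nU-cU',\qquad \cL U=U''+(n+1)U'+nU.\]
For $t<0$ let $\theta_0=\sqrt{-2t/n}$ and $\xi=\ln(|x|\theta_0^{-1/\alpha})$. The function $\phi=\theta_0|x|U(\xi)=|x|^{1+\alpha}e^{-\alpha\xi}U(\xi)$ satisfies
\begin{equation}\label{DL}
-\phi_t=\frac{|x|}{n^2\theta_0}\,\cD U,\qquad \Delta\phi=\frac{\theta_0}{|x|}\,\cL U .
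\end{equation}

\begin{lemma}\label{lem-model}
There is a continuous function $\cF$ on $\R^{n+1}\times\R$, radial in $x$, with
\[\cF(x,0)=|x|^{1+\alpha},\qquad \cF(\lambda x,\lambda^{2\alpha}t)=\lambda^{1+\alpha}\cF(x,t)\quad(\lambda>0),\]
which is a smooth solution of \eqref{model} with $\cF_t<0$ on each of the sets $\{t>0\}$ and $\{x\neq0,\ t\le0\}$. For $t<0$ we have $\cF=\theta_0|x|\Phi(\xi)$, where $\Phi$ increases from $1$ to $\infty$,
\begin{equation}\label{Phi}
\cD\Phi\cdot\cL\Phi=n^2,\qquad \tfrac n3\le\Phi\,\cD\Phi\le n,
\end{equation}
and $\Phi-1\sim a_0|\xi|e^{k\xi}$ as $\xi\to-\infty$ for some $a_0>0$.
\end{lemma}
\begin{proof}
Regard $P=\Phi'$ as a function of $\Phi>1$, and put $D=n\Phi-cP$. The equation in \eqref{Phi} becomes
\begin{equation}\label{phase}
P\frac{dP}{d\Phi}=\frac{n^2}{D}-n\Phi-(n+1)P=2kP-k^2(\Phi-1)+\frac{(D-n)^2}{D}.
\end{equation}
Consider the region
\[\alpha\Big(\Phi-\frac1\Phi\Big)\le P\le\min\Big\{\alpha\Big(\Phi-\frac1{3\Phi}\Big),\ k(\Phi-1)\Big\}.\]
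It has non-empty fibres because $2\alpha<k$, and $n/3\le\Phi D\le n$ holds in it. On the three boundary curves, in the order written, $dP/d\Phi$ equals $-(n+1)$, exceeds $n/\alpha$, and exceeds $k$. So trajectories stay in the region as $\Phi$ decreases. A limit of trajectories starting at $\Phi=j\to\infty$ is a solution on $(1,\infty)$. Since $0<P\le k(\Phi-1)$, the corresponding $\Phi(\xi)$ is defined on $\R$ and increases from $1$ to $\infty$.

The function $z=e^{-k\xi}(\Phi-1)$ satisfies $z'\le0$ and $z''=e^{-k\xi}(D-n)^2/D>0$. The rest point $(\Phi,P)=(1,0)$ has the double eigenvalue $k$, so $D-n=O(e^{3k\xi/4})$ and $z''$ is integrable at $-\infty$. Thus $z'$ has a finite limit $-a_0<0$ there.

From $0<\Phi D\le n$ we see that $e^{-2\alpha\xi}\Phi^2$ decreases and $e^{-2\alpha\xi}(\Phi^2-1)$ does not decrease. So after a translation, $e^{-\alpha\xi}\Phi\to1$ as $\xi\to\infty$. This defines $\cF$ for $t\le0$. By \eqref{DL} and \eqref{Phi}, $\Delta\cF$ is comparable to $\cF/|x|^2$. Hence the concave equation $\cF_t=-1/\Delta\cF$ is locally uniformly parabolic on $\{x\ne0\}$ up to $t=0$, and the Evans--Krylov estimates give smoothness up to that time.

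For $t>0$ put $\cF=t^{(1+\alpha)/(2\alpha)}\Xi(r)$ with $r=|x|t^{-1/(2\alpha)}$. We need
\[\Xi''+\frac nr\Xi'=\frac{2\alpha}{E},\qquad E=r\Xi'-(1+\alpha)\Xi .\]
Take the smooth radial solution with $\Xi(0)=-1$. While $E>0$ we have $\Xi'>0$ and $E'=2\alpha r/E-(n+\alpha)\Xi'$, hence $E\le C(1+r)$. By the definition of $E$, this bounds $\Xi$ and $\Xi'$ on bounded intervals, and then the formula for $E'$ keeps $E$ away from zero. So the solution is global, and $\Delta\Xi\ge C^{-1}(1+r)^{-1}$ gives $\Xi\to\infty$. Finally $(r^{-1-\alpha}\Xi)'=r^{-2-\alpha}E$ is positive and integrable at infinity, so $r^{-1-\alpha}\Xi$ has a positive finite limit. Replacing $\Xi$ by $\lambda^{-1}\Xi(\lambda r)$, we make this limit $1$.
\end{proof}

\section{Removal of Singularity}
We begin by linearizing the flow about its tangent cone. Where $g$ is smooth, put
\[v=-g_t>0,\qquad \cA\eta=v^2\,\ba(Dg):D^2\eta,\qquad \beta=4(|Dg|+|D\eta|)|D\eta| .\]

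\begin{lemma}\label{lem-contact}
If $\eta$ touches $w$ from above at a point where $g$ is smooth, then
\begin{equation}\label{above}
\eta_t\le\cA\eta+v\beta .
\end{equation}
If $\eta$ touches $w$ from below there and $\beta+v|D^2\eta|$ is less than a dimensional constant, then
\begin{equation}\label{below}
\eta_t\ge\cA\eta-Cv\beta-Cv^3|D^2\eta|^2 .
\end{equation}
\end{lemma}
\begin{proof}
For a unit vector $e$, the gradient of $p\mapsto\ln\ba(p)^{-1}(e,e)$ has length at most $4|p|$. Therefore
\[e^{-\beta}\ba(Dg)\le\ba(Dg+D\eta)\le e^{\beta}\ba(Dg).\]
In the first case $D^2(g+\eta)\ge0$, so $0<Q[g+\eta]\le e^\beta Y$, where $Y=v^{-1}+v^{-2}\cA\eta$. By \eqref{visc},
\[v-\eta_t\ge\frac{e^{-\beta}}{Y}\ge2e^{-\beta/2}v-v^2Y\ge v-v\beta-\cA\eta .\]
In the second case $D^2g\ge0$ gives $vQ[g+\eta]\ge1+z$, where $z=v^{-1}\cA\eta-C\beta$ and $|z|\le\frac12$. Hence $v-\eta_t\le v/(1+z)\le v(1-z+2z^2)$.
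\end{proof}

All our comparisons are made on bounded regions and finite time intervals, with barriers $\eta$ that vanish at $x=0$. To prove $w\le\eta$ we exclude a positive maximum of $w-\eta$, and to prove $w\ge\eta$ we exclude a negative minimum. We call such a point a \emph{contact point}. It has $x\ne0$, and in the second case $\eta>0$ there. At a contact point from above in $B_{r_0}$, the Lipschitz bound for $f$ gives $\beta\le C|D\eta|$.

\begin{lemma}\label{lem-kappa}
Let $\max\{t_0,t_*\}<t_1<t_2<T$. Then $w(x,t_2)>0$ for $x\ne0$. For every $L>1$ there is $C$ such that, for small $r$,
\begin{equation}\label{harnack}
\max_{|x|=r}w(x,t_1)\le C\min_{r/L\le|x|\le Lr}w(x,t_2).
\end{equation}
The order of contact is the same for all $t\in(t_*,T)$. If $\Gamma_0$ is smooth and strictly convex, it is at least the order of contact of $\Sigma_0$ with $\cC\Gamma_0$.
\end{lemma}
\begin{proof}
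On $[t_1,t_2]$ the operator $|x|^{-2}\cA$ is uniformly elliptic and $v\le C|x|$. On $\bar B_R$ take $\eta=\epsilon e^{-At}z_+^3$, where $z=\ln(|x|/R)+N(t-t_1)$. At a contact point from below we have $t>t_1$, $|x|<R$ and $z>0$. For small $\epsilon$, \eqref{below} gives $Az^3-Cz^2+C^{-1}z\le0$ with $C$ independent of $A$, which is false for large $A$. So $w\ge\eta$. Since $N$ is arbitrary, $w(\cdot,t_2)>0$ away from the origin.

By Dini's theorem $w/|x|\to0$ as $x\to0$, locally uniformly in time. Theorem \ref{thm-small} therefore applies to $r^{-1}f(rx,t)$ and $g$ on fixed annuli when $r$ is small, and \eqref{harnack} is the Krylov--Safonov Harnack inequality. In particular the order of contact does not increase with time.

Conversely, let $w(\cdot,t_1)=O(|x|^{1+b})$ with $b>0$, and take $\eta=A'e^{At}|x|^{1+b}$ on $\bar B_{r_0}\times[t_1,t_2]$. For large $A'$ it exceeds $w$ on the parabolic boundary, and for large $A$ it violates \eqref{above}. So $w\le\eta$, and the order does not decrease. This argument allows $t_1=0$ when $\Gamma_0$ is smooth and strictly convex.
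\end{proof}

Until we come to polyhedra, we use the coordinates of Lemma \ref{lem-cone} and write $w=\theta|x|W(\rho,\omega,\tau)$. Put
\[\cH V=V_\tau-V_{\rho\rho}-(n+1)V_\rho-\Delta_{\Sph^n}V-2nV,\]
and let $|V|_2$ be the pointwise size of $V$ and its first two derivatives on $\R\times\Sph^n$. Lemma \ref{lem-cone} gives $v=\frac{|x|}{n\theta}(1+O(e^{-\delta\tau}))$ and $|Dg|\le C\theta$. For $\eta=\theta|x|V$ we have $\eta_t=\frac{|x|}{n^2\theta}(V_\tau-nV)$. So for large $\tau$, Lemma \ref{lem-contact} takes the form
\begin{align}
\cH V&\le Ce^{-\delta\tau}(1+|V|_2)|V|_2&&\text{at a contact from above,}\label{Habove}\\
\cH V&\ge-C(e^{-\delta\tau}+|V|_2)|V|_2&&\text{at a contact from below with $|V|_2$ small.}\label{Hbelow}
\end{align}
Since $f$ is non-increasing in time, a contact from above also has $(g+\eta)_t\le0$, so $V_\tau-nV\le2n$. This remains true at a lateral boundary point, provided the region does not grow with time. In such a region,
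\begin{equation}\label{cap}
\text{if $V_\tau\ge2nV$, then every contact point from above has $V\le2$.}
\end{equation}

To locate the front we use the variables
\[\ell(\tau)=e^{-c\tau}\tau^{\frac3{2k}},\qquad y=\ln\frac{\ell(\tau)}{|x|},\qquad \zeta=\frac y{\sqrt\tau},\qquad Z=e^{ky}W .\]
For any function $Y(y,\omega,\tau)$ one computes $\cH(e^{-ky}Y)=e^{-ky}\cP Y$, where
\[\cP Y=Y_\tau-Y_{yy}-\Delta_{\Sph^n}Y-\frac3{2\tau}Y+\frac3{2k\tau}Y_y .\]

\begin{lemma}\label{lem-front}
For large $\tau$ we have $Z\ge C^{-1}y$ on $0\le y\le\sqrt\tau$. If $\kappa>k$, there is $y_1$ such that also $Z\le Cy(1+\zeta)^{-5}$ on $y\ge y_1$.
\end{lemma}
\begin{proof}
Let $G=\zeta e^{-\zeta^2/4}$ and $J=\zeta(1+\zeta)^{-5}$, and set
\[Z^0=\tau^{1/2}G,\qquad Z^\pm=Z^0\pm\tau^{1/4}(J-BG).\]
Since $G''+\frac\zeta2G'+G=0$, we have $\cP Z^0=\frac3{2k\tau}G'$ and
\[\pm\cP Z^\pm=\tau^{-3/4}\Big(-J''-\frac\zeta2J'-\frac54J+\frac B4G\Big)+O\big(\tau^{-1}(1+\zeta)^{-4}\big).\]
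The terms in $J$ add up to $10$ at $\zeta=0$, and their sum is asymptotic to $\frac34\zeta^{-4}$ at infinity. So we can fix $B$ such that, for large $\tau$ and all $y\ge0$,
\begin{equation}\label{Zpm}
\pm\cP Z^\pm\ge C^{-1}\tau^{-3/4}(1+\zeta)^{-4}.
\end{equation}

For the lower bound take $V=\epsilon e^{-ky}Y$ with $Y=Z^--1+e^{-y/2}$, on $y\ge0$, $\tau\ge\tau_0$. It vanishes at $y=0$. Where $Y>0$ we have $2\tau^{1/4}G>J$, so $\zeta\le C\sqrt{\ln\tau}$. There \eqref{Zpm} gives
\[\cP Y\le\cP Z^-+\tfrac3{2\tau}-\tfrac14e^{-y/2}\le-\tau^{-1}-\tfrac14e^{-y/2}.\]
On the other hand $|Y|_2\le C(1+y)$, so at a contact point \eqref{Hbelow} gives
\[\cP Y\ge-C(1+y)e^{-\delta\tau}-C\epsilon(1+y)^2e^{-ky}.\]
As $y\le\tau$ and $k>1$, these inequalities are incompatible for large $\tau_0$ and small $\epsilon$. Since $W>0$, we can decrease $\epsilon$ so that $V\le W$ at $\tau_0$. Hence $Z\ge\epsilon Y$. For $y\le\sqrt\tau$ and large $\tau$ we have $Y\ge y(e^{-1/4}-\tau^{-1/4}-\frac12)\ge y/4$.

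For the upper bound take $V=Ae^{-ky}Z^+$ on the shrinking region $y\ge y_1$, $\tau\ge\tau_0$. From $Z^+\ge\frac12\tau^{1/2}G+\tau^{1/4}J$ we get
\[C^{-1}\min\{y,\tau^{1/4}\}(1+\zeta)^{-4}\le Z^+\le Cy(1+\zeta)^{-5},\]
while $|Z^+_y|+|Z^+_{yy}|+|Z^+_\tau|\le C(1+\zeta)^{-4}$. Since $ck>4n$, for large $y_1$ and $\tau_0$ this implies $|V|_2\le CV$ and $V_\tau\ge2nV$, the derivative being taken at fixed $x$. Also $\cH V\ge C^{-1}\tau^{-5/4}V$ by \eqref{Zpm}. These constants do not depend on $A$. For large $\tau_0$, \eqref{cap} and \eqref{Habove} therefore exclude interior contact points. We now choose $A$ so that $V>2$ on $y=y_1$ and $V\ge W$ at $\tau_0$. The latter is possible because $\kappa>k$. By \eqref{cap} there is no contact on $y=y_1$ either. So $Z\le AZ^+$.
\end{proof}

\begin{theorem}\label{thm-exp}
Let the origin be a vertex of a convex body in $\R^{n+2}$, with waiting time $T$ and order of contact $\kappa$. Write $\Sigma_T$ near $0$ as the graph of $f(\cdot,T)$ over its tangent plane. With $\alpha_\kappa$ as in \eqref{alphak},
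\[\liminf_{x\to0}\frac{\ln f(x,T)}{\ln|x|}=1+\alpha_\kappa,\qquad
\limsup_{s\downarrow0}\frac{\ln\dist(0,\Sigma_{T+s})}{\ln s}=\frac{1+\alpha_\kappa}{2\alpha_\kappa}.\]
\end{theorem}
\begin{proof}
Since $f$ is Lipschitz, $\dist(0,\Sigma_{T+s})$ is comparable to $-f(0,T+s)$. We first prove the inequality $\ge$ for the first limit and $\le$ for the second. Both are trivial if $\kappa=0$. Otherwise let $0<\mu<\min\{\kappa,k\}$ and $c'>c_\mu$, and take $V=Ae^{\mu(\rho+c'\tau)}$ on $|x|\le r_0$, $\tau\ge\tau_0$. Then $V_\tau\ge2nV$ and $\cH V=\mu(c'-c_\mu)V$. As in the last proof, \eqref{cap} and \eqref{Habove} give $W\le V$ if $\tau_0$ and then $A$ are large. Evaluating at the time $t$ for which $|x|=e^{-c'\tau}$, we find for small $x$
\[f(x,T)\le f(x,t)\le C_0|x|^{1+b},\qquad b=n/c'.\]
Now let $s=9(n+1)C_0^2r^{2b}$ with $r$ small. On $\bar B_r\times[T,T+s]$ the function
\[\phi=C_0r^{1+b}\big(1+2|x|^2/r^2-2(t-T)/s\big)\]
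satisfies $-\phi_tQ[\phi]\le-\phi_t\Delta\phi=\frac89$, and $\phi\ge f$ on the parabolic boundary. Hence $f(0,T+s)\le-C_0r^{1+b}=-C^{-1}s^{(1+b)/(2b)}$. Letting $b\uparrow\alpha_\kappa$ proves the two inequalities.

For the converse, suppose that $W\ge\epsilon$ on a sphere $|x|=r$ at a time $\tau$ which is large depending on $\epsilon\in(0,1)$. By convexity, $f\ge(1+\frac\epsilon2)\theta(|x|-r)$ everywhere at that time. Comparison with \eqref{round} gives
\begin{equation}\label{convert}
f(x,T)\ge f\big(x,T+\tfrac{n\epsilon}8\theta^2\big)\ge\sqrt{\epsilon/2}\;\theta|x|-2\theta r .
\end{equation}
If this happens for a fixed $\epsilon$ along a sequence $\theta\to0$ with $r=\theta^{c'/n+o(1)}$, then the first limit is at most $1+n/c'$ and the second is at least $\frac12(1+c'/n)$. Lemma \ref{lem-front} at $y=1$ provides such a sequence with $c'=c$. This settles the case $\kappa\ge k$, and it shows in every case that $f(x,T)>0$ for $x\ne0$.

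Let $\kappa<\mu<k$. Take $\sigma>0$ so small that $c'=c_\mu-4\sigma^2/\mu$ exceeds $n+1+2\mu$, and fix a large $\tau_0$. By the definition of $\kappa$ and \eqref{harnack}, there are $\rho_j\to-\infty$ with $W(\cdot,\tau_0)\ge C^{-1}e^{\mu\rho}$ on $|\rho-\rho_j|\le\pi/(2\sigma)$. Put
\[z=\rho-\rho_j+(n+1+2\mu)(\tau-\tau_0),\qquad V=\epsilon e^{\mu(\rho+c'\tau)}\cos^2(\sigma z)\quad\text{on }|z|\le\frac\pi{2\sigma}.\]
Then $\cH V=-2\sigma^2\epsilon e^{\mu(\rho+c'\tau)}$. Along $z=0$ the quantity $\rho+c'\tau$ increases, and it vanishes at a time $\tau_j\to\infty$. For $\tau\le\tau_j$ we have $|V|_2\le C\epsilon e^{\mu(\rho+c'\tau)}\le C'\epsilon$. By \eqref{Hbelow}, $W\ge V$ up to time $\tau_j$, for some $\epsilon$ independent of $j$. Thus $W\ge\epsilon$ on $|x|=e^{-c'\tau_j}$ at time $\tau_j$. We conclude by letting $\sigma\to0$ and $\mu\downarrow\kappa$.
\end{proof}

\begin{theorem}\label{thm-main}
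In the setting of Theorem \ref{thm-exp}, suppose that $\kappa>\sqrt{2n}$. Then there is a constant $A>0$ such that, with $\ell_s=A\,s^{\frac1{2\alpha}}|\ln s|^{\frac3{2k}}$,
\[f_s(x,t):=\frac{f(\ell_sx,\,T+st)}{\ell_s\sqrt s}\longrightarrow\cF(x,t)\qquad\text{as }s\downarrow0,\]
locally uniformly on $\R^{n+1}\times\R$. Here $\cF$ is the function of Lemma \ref{lem-model}. The convergence is smooth on compact subsets of $\{t>0\}$ and of $\{x\ne0,\ t\le0\}$.
\end{theorem}

The constant $A$ is determined ahead of the front, by the next lemma.

\begin{lemma}\label{lem-match}
Suppose $\kappa>k$. There are $a_1>0$ and $y_2$ such that, for every $\epsilon>0$ and all large $\tau$,
\[\big|Z-a_1ye^{-y^2/(4\tau)}\big|\le\epsilon y+C_\epsilon\qquad\text{on }y_2\le y\le\tfrac12\sqrt\tau .\]
\end{lemma}
\begin{proof}
Near a given point, rescale $x$ by $|x|$, time by $\theta^2$ and height by $\theta|x|$. By Lemma \ref{lem-cone}, the derivatives of the rescaled $g$ are uniformly bounded. By Lemma \ref{lem-front}, Theorem \ref{thm-small} applies when $y\ge y_2$ for a large $y_2$. So $W$ is smooth there and $|Z|_2\le Cy(1+\zeta)^{-5}$. Taking $V=W$ in \eqref{Habove} and \eqref{Hbelow}, we obtain
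\begin{equation}\label{PZ}
|\cP Z|\le Ce^{-y/2}+C\tau^{-2}(1+\zeta)^{-4}\qquad\text{on }y\ge y_2.
\end{equation}

Let $\chi(y)\ge0$ be smooth, with $\chi=0$ for $y\le y_2$ and $\chi=y$ for $y\ge y_2+1$. Let $d\omega$ be the normalized measure on $\Sph^n$, and put $M(\tau)=\tau^{-3/2}\iint\chi Z\,dy\,d\omega$. By \eqref{PZ} and Lemma \ref{lem-front},
\[M'=\tau^{-3/2}\iint\Big(\chi\,\cP Z+\chi''Z+\frac3{2k\tau}\chi'Z\Big)dy\,d\omega=O(\tau^{-3/2}).\]
So $M$ has a limit $M_\infty$, which is positive by the lower bound for $Z$.

In the variable $y-\frac3{2k}\ln\tau$, the function $\tau^{-3/2}Z$ solves the heat equation on $\R\times\Sph^n$ with right side $\tau^{-3/2}\cP Z$. The interior gradient estimate at scale $\sqrt\tau$ gives $|Z_y|+|\nabla_\omega Z|\le C$ when $\zeta$ lies in a compact subset of $(0,\infty)$. Hence, as $\lambda\to\infty$, the functions $\lambda^{-1}Z(\lambda y,\omega,\lambda^2\tau)$ subconverge locally uniformly on $\{y>0,\tau>0\}$ to a limit $Z_\infty$ independent of $\omega$. The function $u=\tau^{-3/2}Z_\infty$ satisfies
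\[u_\tau=u_{yy},\qquad 0\le u\le C\tau^{-3/2}y(1+\zeta)^{-5},\qquad \int_0^\infty yu\,dy=M_\infty .\]
The measure $yu\,dy$ concentrates at $y=0$ as $\tau\to0$. Representing $u$ by the Dirichlet heat kernel of the half-line, we get $Z_\infty=a_1Z^0$ with $a_1=M_\infty/(2\sqrt\pi)$. The limit is therefore unique, and there is $\tau_\epsilon$ such that $|Z-a_1Z^0|\le\epsilon Z^0$ on $\zeta=\frac12$ for $\tau\ge\tau_\epsilon$.

Finally let $Y=2-4\zeta^2-\frac12e^{-y/2}$. For $0\le\zeta\le\frac12$ and large $\tau$ we have $\frac12\le Y\le2$ and $\cP Y\ge\tau^{-1}+\frac18e^{-y/2}$. By \eqref{PZ} and $|\cP Z^0|\le C/\tau$, the maximum principle on $\{y_2\le y\le\frac12\sqrt\tau,\ \tau\ge\tau_\epsilon\}$ gives $|Z-a_1Z^0|\le\epsilon Z^0+C_\epsilon Y$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-main}]
The function $f_s$ solves $-\partial_tf_s\;\ba(\sqrt s\,Df_s):D^2f_s=1$. Let $\overline f$ and $\underline f$ be the upper and lower half-relaxed limits of the whole family $f_s$ as $s\downarrow0$. Where they are locally bounded, they satisfy the first and the second line of \eqref{visc}, respectively, with $\Delta$ in place of $Q$; see \cite[Section 6]{CIL}. We will show that $\overline f\le\cF\le\underline f$.

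\emph{Step 1: reduction to profiles for $t<0$.} At the point $(\ell_sx,T+st)$ we have $\theta=\sqrt s\,\theta_0$ and $\tau\sim|\ln s|/(2n)$. Hence $-y\to\xi+\xi_0$, where $\xi_0=\ln A+\frac3{2k}\ln(2n)$. It follows that
\[\overline f=\theta_0|x|\,\overline U(\xi,\omega),\qquad\underline f=\theta_0|x|\,\underline U(\xi,\omega),\]
where $\overline U$ and $\underline U$ are the half-relaxed limits of $1+W$ as $\tau\to\infty$ at $y=-\xi-\xi_0$. We choose $A$ so that $a_1e^{k\xi_0}=a_0$. By Lemmas \ref{lem-model} and \ref{lem-match}, uniformly in $\omega$,
\begin{equation}\label{ratio}
\frac{\overline U-1}{\Phi-1}\to1\quad\text{and}\quad\frac{\underline U-1}{\Phi-1}\to1\qquad\text{as }\xi\to-\infty.
\end{equation}
Monotonicity of $f$ in time shows that $e^{-\alpha\xi}\overline U$ is non-increasing in $\xi$, so $\overline U$ is locally bounded. Convexity shows that $\underline U$ is non-decreasing in $\xi$, so $\underline U>1$.

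\emph{Step 2: $\overline U\le\Phi$.} Suppose the first quotient in \eqref{ratio} equals $\lambda_0>1$ at some point. Since $\cD\Phi\to0$ at $+\infty$, there is $\xi_1$ to the right of this point at which $n+\lambda_0(\cD\Phi-n)<0$. By \eqref{ratio}, the quotient attains a maximum $\lambda\ge\lambda_0$ on $\xi\le\xi_1$. Put $\Theta=1+\lambda(\Phi-1)$. At $\xi_1$ we have $\cD\Theta<0$, which says that $e^{-\alpha\xi}\Theta$ is strictly increasing there. As $e^{-\alpha\xi}\overline U$ is non-increasing, the maximum is not attained at $\xi_1$. At an interior maximum, \eqref{DL} and \eqref{visc} give $\cD\Theta\cdot\cL\Theta\ge n^2$. But $\cD\Phi<n<\cL\Phi$ by \eqref{Phi}, so
\[\cD\Theta\cdot\cL\Theta=n^2+\lambda(\lambda-1)(\cD\Phi-n)(\cL\Phi-n)<n^2,\]
a contradiction.

\emph{Step 3: $\underline U\ge\Phi$.} Let $\Theta_\epsilon=\Phi-\epsilon e^{k\xi}$. The function $e^{-k\xi}\Phi$ decreases from $\infty$ to $0$, so there is a unique $\xi_\epsilon$ at which $\epsilon ke^{k\xi}=\alpha\Phi$, and $\xi_\epsilon\to\infty$ as $\epsilon\to0$. Since $\Phi'<\alpha\Phi$, we have $\Theta_\epsilon'(\xi_\epsilon)<0$. Put $z=\epsilon(ck-n)e^{k\xi}$. Then $\cD\Theta_\epsilon=\cD\Phi+z$ and $\cL\Theta_\epsilon=\cL\Phi-z$. We claim that for small $\epsilon$,
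\begin{equation}\label{zsmall}
z<n(\Phi-\Phi^{-1})\le\cL\Phi-\cD\Phi\qquad\text{on }\xi\le\xi_\epsilon .
\end{equation}
The second inequality follows from \eqref{Phi}. The first holds where $\Phi^2>k/\alpha$ because $z\le n(1-\alpha/k)\Phi$. On the remaining half-line it holds because $\Phi-1\ge C^{-1}e^{k\xi}$ there.

Since $ck-n>2n$, \eqref{zsmall} gives $\Theta_\epsilon>1$ on $\xi\le\xi_\epsilon$. It also shows that $(\cD\Theta_\epsilon,\cL\Theta_\epsilon)$ lies in the open convex set $\{(p,q):p>0,\ pq>n^2\}$, whose boundary contains $(n,n)$. So the same is true for $1+\lambda(\Theta_\epsilon-1)$ whenever $0<\lambda\le1$. Now suppose that the infimum $\lambda$ of $(\underline U-1)/(\Theta_\epsilon-1)$ over $\xi\le\xi_\epsilon$ is less than $1$. By \eqref{ratio} it is attained, and hence positive. It is not attained at $\xi_\epsilon$, where the denominator strictly decreases and the numerator does not. An interior minimum contradicts \eqref{visc}. Thus $\underline U\ge\Theta_\epsilon$ on $\xi\le\xi_\epsilon$, and we let $\epsilon\to0$.

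We have shown that $f_s\to\cF$ locally uniformly on $\{t<0\}$. The axis $x=0$ is included by convexity.

\emph{Step 4: $t\ge0$.} Monotonicity in time gives $\overline f\le|x|^{1+\alpha}$ for $t\ge0$. For a bound from below, fix $r>0$ and put $m=(1+\alpha)r^\alpha$, so that $\cF(x,-1)\ge|x|^{1+\alpha}\ge m|x|-\alpha r^{1+\alpha}$. For small $s$,
\[f_s(x,-1)\ge m|x|-\alpha r^{1+\alpha}-1\qquad\text{on }\R^{n+1}.\]
Indeed, this holds on a large ball by the convergence just proved, and outside the ball convexity gives $f_s\ge m|x|$. Comparison with \eqref{round} yields
\[\underline f(x,t)\ge\sqrt{m^2-2(t+1)/n}\;|x|-\alpha r^{1+\alpha}-1\]
for $t\ge-1$, as long as the radicand is positive. So $\underline f$ is locally bounded. Taking $r=|x|$, we get $\underline f\ge(1-o(1))|x|^{1+\alpha}$ as $|x|\to\infty$, uniformly on bounded subintervals of $[-1,\infty)$. Note also that $\cF\sim|x|^{1+\alpha}$ in the same sense.

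For $t>0$ the function $\cF^\lambda(x,t)=\lambda\cF(x,\lambda^{-3}t)$ satisfies $-\cF^\lambda_t\Delta\cF^\lambda=\lambda^{-1}$. If $\lambda>1$, it lies above $\overline f$ at $t=0$ and near spatial infinity, and it cannot touch $\overline f$ from above. So $\overline f\le\cF^\lambda$ for $t\ge0$. If $\lambda<1$, the function $\cF^\lambda(x,t+\epsilon)$ lies below $\underline f$ at $t=-\epsilon$ and near spatial infinity, and it cannot touch $\underline f$ from below. So $\underline f(x,t)\ge\cF^\lambda(x,t+\epsilon)$ for $t\ge-\epsilon$. Letting $\lambda\to1$ and $\epsilon\to0$ proves the locally uniform convergence. Smooth convergence then follows from Theorem \ref{thm-small} as we now explain. On a small cylinder where $\cF$ is smooth, the implicit function theorem gives smooth solutions $\phi_s$ of the equation for $f_s$ which converge smoothly to $\cF$ on a slightly smaller cylinder. We apply Theorem \ref{thm-small} to $f_s$ and $\phi_s$.
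\end{proof}

\begin{corollary}\label{cor-rates}
If $\kappa>\sqrt{2n}$, then $\Sigma_T$ is of class $C^{1,\alpha}$ near the vertex, and it is not of class $C^{1,b}$ for any $b>\alpha$. There are $A_1,A_2,A_3>0$ such that, as $x\to0$ and $s\downarrow0$,
\[f(x,T)\sim A_1|x|^{1+\alpha}\big|\ln|x|\big|^{-\frac{3\alpha}{2k}},\qquad
\dist(0,\Sigma_{T+s})\sim A_2\,s^{\frac{1+\alpha}{2\alpha}}|\ln s|^{\frac3{2k}},\]
and the mean curvature at a point of $\Sigma_{T+s}$ nearest to $0$ is asymptotic to $A_3\,s^{-\frac{1-\alpha}{2\alpha}}|\ln s|^{-\frac3{2k}}$.
\end{corollary}
\begin{proof}
Choose $s$ with $\ell_s=|x|$. Theorem \ref{thm-main} at $t=0$ gives $f(x,T)\sim|x|\sqrt s$ and $|D^2f(x,T)|\le C\sqrt s/|x|\le C|x|^{\alpha-1}$. This proves the claims about $\Sigma_T$. At $t=1$ the theorem shows that the slope of $f(\cdot,T+s)$ on $B_{\ell_s}$ is $O(\sqrt s)$. So the distance is asymptotic to $|\cF(0,1)|\ell_s\sqrt s$, and the mean curvature to $\Delta\cF(0,1)\sqrt s/\ell_s$.
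\end{proof}

It remains to find $\kappa$ for polyhedra in $\R^3$, so from now on $n=1$. For $\gamma\in(0,\pi)$ let $\Psi_\gamma$ be the positive even solution of
\[\Psi''+\Psi=-\Psi^{-1}\quad\text{on }I_\gamma=(-\tfrac\gamma2,\tfrac\gamma2),\qquad\Psi(\pm\tfrac\gamma2)=0 .\]
The first integral of this equation gives the parametrization
\begin{equation}\label{Psi}
\Psi_\gamma(\vartheta)=m^{-1/2}e^{-z^2/2},\qquad\vartheta=\int_0^z\frac{e^{-\sigma^2/2}\,d\sigma}{\sqrt{m+q(\sigma)}},\qquad q(\sigma)=\frac{1-e^{-\sigma^2}}{\sigma^2},
\end{equation}
with $z\in\R$. As $m$ increases from $0$ to $\infty$, the length $\gamma$ decreases from $\pi$ to $0$. So $\Psi_\gamma$ exists, is unique, and increases with $\gamma$. At a small distance $d$ from the endpoints, $C^{-1}d\le\Psi_\gamma\le Cd|\ln d|^{1/2}$. We define the decreasing function
\[\Lambda(\gamma)=\inf\Big\{\int u'^2+\Psi_\gamma^{-2}u^2:\ u\in C_c^\infty(I_\gamma),\ \int u^2=1\Big\}.\]
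Since $\Psi_\gamma$ is a positive solution of $-\Psi''=(1+\Psi^{-2})\Psi$, we have $\int u'^2\ge\int(1+\Psi_\gamma^{-2})u^2$. Hence
\begin{equation}\label{Lambda}
(\pi/\gamma)^2<\Lambda(\gamma)\le2(\pi/\gamma)^2-1 .
\end{equation}

\begin{theorem}\label{thm-poly}
At a vertex of a convex polyhedron in $\R^3$, the order of contact is $\kappa=\sqrt{\Lambda(\gamma)}-1$, where $\gamma$ is the largest face angle at the vertex.
\end{theorem}
\begin{proof}
Choose $e_3$ interior to $\cC\hat\Gamma_0$, so that $w(\cdot,0)=0$ on $\bar B_{r_0}$ for small $r_0$. We identify $\cC\Gamma_0$ with $\R^2$ by vertical projection. On a face with angle $\gamma_i$, take polar coordinates $(r,\vartheta)$ with $\vartheta\in I_{\gamma_i}$, let $\Delta_0$ be the Laplacian of the face, and put $\psi=r\Psi_{\gamma_i}(\vartheta)$. The function $\psi$ is continuous and vanishes on the edges. The estimate of Theorem \ref{thm-CD} passes to the weak solution and to its tangent cone. So for small $t$,
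\begin{equation}\label{vbound}
v\le C|x|t^{-1/2},\qquad\text{and}\qquad w\le g(\cdot,0)-g\le C\sqrt t\ \text{ on }\bar B_{r_0}.
\end{equation}

\emph{Step 1: as $t\to0$, the coefficients of $2t\cA$ converge to those of $\psi^2\Delta_0$, uniformly on $|x|=1$.} The coefficient matrix of $\cA$ is $H^{-2}$ times the inverse metric of the graph of $g$. This inverse metric is bounded, and it converges locally uniformly away from the edges. So it suffices to show that $\sqrt{2t_j}/H(X_j)\to\psi(X)$ whenever $t_j\to0$ and $X_j\in\Gamma_{t_j}$ tends to $X\in\Gamma_0$.

The polar curve $\Gamma_t^*$ moves by curve shortening flow. At the point $\nu(X_j)$ it has unit normal $X_j$ and curvature $1/H(X_j)$. The initial curve $\Gamma_0^*$ is a polygon with exterior angles $\gamma_i$. Rescale this flow parabolically by $t_j^{-1/2}$ about $(\nu(X_j),0)$. By \eqref{vbound} the curvature is at most $Ct^{-1/2}$. So a subsequence converges, smoothly for $t>0$, to a planar flow of convex Lipschitz graphs which stays within $C\sqrt t$ of a line or of the boundary of a sector. The maximum principle determines such a flow uniquely. In the first case it is static, and $X$ lies on an edge, so $\psi(X)=0$. In the second case it is the expanding solution with support function $-\sqrt{2t}\,\Psi_{\gamma_i}$, whose curvature at the point with normal $X$ is $\psi(X)/\sqrt{2t}$. This proves the claim.

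\emph{Step 2: $\kappa\ge b$ if $b>0$ and $(1+b)^2<\Lambda(\gamma)$.} On each face write $\Psi=\Psi_{\gamma_i}$. Let $u>0$ be the first Dirichlet eigenfunction of $-\partial_\vartheta^2+\min\{\Psi^{-2},N\}$, with eigenvalue $\Lambda_N$. As $N\to\infty$ we have $\Lambda_N\uparrow\Lambda(\gamma_i)\ge\Lambda(\gamma)$, so we may assume $\Lambda_N>(1+b)^2$. The function $S=r^{1+b}(u+\epsilon)$ satisfies
\[\psi^2\Delta_0S-S\le r^{1+b}\Big[-\big(\Lambda_N-(1+b)^2\big)\Psi^2u+\epsilon\big((1+b)^2\Psi^2-1\big)\Big].\]
For small $\epsilon$ the bracket is negative on the closed interval. These functions fit together continuously along the edges. We smooth the corners within angular distance $d$ of the edges, keeping the homogeneity. On $|x|=1$ this changes $S$ by $O(d)$, and in the modified region $\psi^2|D^2S|=O(d|\ln d|)$. For small $d$ we obtain a positive $C^2$ function on $\R^2\setminus\{0\}$, homogeneous of degree $1+b$, with $S-\psi^2\Delta_0S\ge C^{-1}|x|^{1+b}$.

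Take $\eta=A\sqrt t\,S$ on $\bar B_{r_0}$. For large $A$ it exceeds $w$ on $|x|=r_0$, by \eqref{vbound}. At a contact point, \eqref{above} would give $S-2t\cA S\le C\sqrt t\,|x|^{1+b}$. By Step 1 this is false for small $t$. So $w\le\eta$ for small $t$, and $\kappa\ge b$.

\emph{Step 3: $\kappa\le b$ if $b>0$ and $(1+b)^2>\Lambda(\gamma)$.} On a face with angle $\gamma$, choose a compact interval $I\subset I_\gamma$ so large that $(1+b)\Psi<1$ at its endpoints and that the first Dirichlet eigenvalue $\Lambda_I$ of $-\partial_\vartheta^2+\Psi^{-2}$ on $I$ is less than $(1+b)^2$. Let $u>0$ be the eigenfunction and put $S=r^{1+b}(u-\epsilon)$. For small $\epsilon$, on the sector over $I$,
\[\psi^2\Delta_0S-S=r^{1+b}\Big[\big((1+b)^2-\Lambda_I\big)\Psi^2u+\epsilon\big(1-(1+b)^2\Psi^2\big)\Big]\ge C^{-1}|x|^{1+b}.\]
Take $\eta=\epsilon'\sqrt t\,S$ on the part of this sector with $|x|\le R$. On its parabolic boundary either $\eta\le0$ or $w=\infty$. By \eqref{vbound} we have $\beta+v|D^2\eta|\le C\epsilon'$, and at a contact point \eqref{below} would give $2t\cA S-S\le C(\sqrt t+\epsilon')|x|^{1+b}$. This is false for small $t$ and $\epsilon'$. So $w\ge\eta$ for small $t$, and $\kappa\le b$.
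\end{proof}

\begin{remark}
We comment on the scope of these results.
\begin{enumerate}
\item By Lemma \ref{lem-kappa}, Theorem \ref{thm-main} applies in every dimension if $\Gamma_0$ is smooth and strictly convex and $\Sigma_0$ is within $O(|X|^{1+b})$ of $\cC\Gamma_0$ for some $b>\sqrt{2n}$. This includes every convex body which agrees with such a cone near its vertex.
\item Lemma \ref{lem-front} and \eqref{convert} show that, up to constants, no vertex is flatter at time $T$ or detaches faster than in Corollary \ref{cor-rates}.
\item For $\kappa\le\sqrt{2n}$ we have determined the exponents but not a limiting profile. For $n\ge2$ there are also waiting singular points whose tangent cone contains a line, and these are not treated here.
\end{enumerate}
\end{remark}

\begin{example}[The cube in $\R^3$]\label{ex-cube}
Here $\gamma=\pi/2$ and $T=\ln\frac43$. Since $q(\sigma)=\int_0^1e^{-\lambda\sigma^2}d\lambda$, the mean of $q$ for the standard Gaussian measure is $\int_0^1(1+2\lambda)^{-1/2}d\lambda=\sqrt3-1$. Jensen's inequality in \eqref{Psi} gives $\frac\pi4\ge\sqrt{\pi/2}\,(m+\sqrt3-1)^{-1/2}$, so $m\ge\frac8\pi+1-\sqrt3>1.8$. From $q\ge e^{-\sigma^2}$ we get $z^2\ge(m+1)\vartheta^2$, and hence $\Psi_\gamma^{-2}=me^{z^2}\ge1.8+5\vartheta^2$. If $\int u^2=1$ and $E=\int u'^2$, then $E\ge4$, and Heisenberg's inequality gives $\int\vartheta^2u^2\ge1/(4E)$. Therefore
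\[\Lambda(\pi/2)\ge1.8+4+\tfrac5{16}>(1+\sqrt2)^2,\]
and $\kappa>\sqrt2$. At each corner $p$ we obtain the following.
\begin{enumerate}
\item The rescaled flow converges to the rotationally symmetric solution $\cF$.
\item Near $p$, the surface $\Sigma_T$ is of class $C^{1,(\sqrt2-1)/2}$. Its height over the tangent plane is asymptotic to $A_1|x|^{(1+\sqrt2)/2}\big|\ln|x|\big|^{-3(2-\sqrt2)/8}$.
\item The surface leaves the corner at the rate $\dist(p,\Sigma_{T+s})\sim A_2\,s^{3/2+\sqrt2}|\ln s|^{3\sqrt2/4}$.
\end{enumerate}
Since $\Lambda$ is decreasing, the same holds at every polyhedral vertex without an obtuse face angle. This covers the regular tetrahedron, octahedron and icosahedron. For the regular dodecahedron, \eqref{Lambda} gives $\Lambda(3\pi/5)\le\frac{41}9<(1+\sqrt2)^2$. So its vertices have a strictly smaller H\"older exponent at the waiting time than those of the other four Platonic solids.
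\end{example}

\end{document}
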